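\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{notation}[theorem]{Notation}
\newenvironment{proof}{\par\noindent{\it Proof:}\hspace{7pt}}{\hfill$\blacksquare$\par\vspace{10pt}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\en}[1]{\Vert #1\Vert_{\mathrm{ex}}}
\newcommand{\DC}{\sigma_{\mathrm{DC}}}

\begin{document}

\title{DC--Conductivity of Interacting Lattice Fermions at Equilibrium:\\ Ohm's Law at Every Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Ohm's law in the DC--regime for an isolated, translation invariant system of interacting fermions. The model is the half--filled chain with unit hopping and nearest--neighbor interaction $V$, $|V|>2$, that is, the easy--axis XXZ chain at zero magnetization. At every positive temperature, its conductivity measure has a finite and strictly positive density at zero frequency. Slowly varying fields therefore induce a proportional linear response current and produce heat according to Joule's law, and the Einstein relation holds. No disorder, noise, reservoir or hydrodynamic assumption is used. The proof constructs pairs of conserved densities that cannot pass through each other, up to exponentially small errors, and turns this property into an identity for the current.
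\end{abstract}

\tableofcontents

\section{Introduction}

Bru and de Siqueira Pedra \cite{BP} derived Ohm and Joule's laws for lattice fermions with short--range interactions and attached a conductivity measure to such systems. Their theorems concern fields of finite duration, that is, the AC--regime, and leave the structure of the measure open. Behind their work stands the expectation that interactions produce electric resistance even in a perfect crystal. This is a statement about the conductivity measure at zero frequency. An atom there means that currents never decay, whereas a finite resistance requires a finite, non--zero density.

We prove this statement for the simplest interacting model in the class of \cite{BP}: spinless fermions on $\mathbb Z$ at half filling, with a nearest--neighbor interaction larger in modulus than twice the hopping amplitude.

\begin{itemize}
\item At every positive temperature, the DC--conductivity exists and is finite and strictly positive.
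\item The linear response current of a slowly varying field equals this constant times the field. The heat production obeys Joule's law, and density correlations spread with the diffusion constant given by the Einstein relation.
\end{itemize}

This model is the standard test case for transport in one dimension, see the review \cite{Rev}. Simulations indicate diffusion \cite{Zn}, generalized hydrodynamics predicts the diffusion constant \cite{DBD,GV,YKBI}, and Bethe ansatz arguments for its finiteness are given in \cite{Car}. These works are not mathematical proofs. Exact results are available in the limit of infinite interaction \cite{IKFS}, and there are \emph{lower} bounds on the diffusion constant \cite{Pr14,MKP,Do1}. We know of no published proof that the conductivity is finite, or that it exists, at any positive temperature. The hypotheses cannot simply be dropped. Transport is ballistic away from half filling \cite{ZNP} and for a dense set of weaker interactions \cite{Pr11}, at least at high temperature, and the conductivity is expected to be infinite at $|V|=2$ \cite{IDMP}.

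The physical picture behind the proof is that of \cite{GV}: Large domains of occupied or empty sites hardly move by themselves and are displaced at random by small ones. We make it exact with a \emph{carrier} of capacity $s$ that runs along the chain, as in the box--ball system \cite{TM}. The places where the carrier overflows and those where it runs empty define two conserved densities. They are of the same type as the quasi--local charges of \cite{IMP}, and their currents are obtained in the spirit of \cite{Po}. A carrier cannot be full and empty at once, so the two densities do not cross, up to an error $\ee^{-cs}$. We express this with the $T\bar T$ bracket of \cite{Za,BBL}. The current then becomes a bilinear expression in conserved quantities, whose low--frequency spectrum can be computed. That diffusion arises from such expressions was proposed in \cite{MDY,Do1}.

We do not evaluate the conductivity by the Bethe ansatz. As in \cite{BP}, the field strength tends to zero before any other limit is taken.

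The main assertions are Theorem \ref{main} and Corollary \ref{ohm}. The paper has three further parts:
\begin{itemize}
\item Section \ref{setting} defines the model and its transport coefficients.
\item Section \ref{results} states Ohm and Joule's laws.
\item Section \ref{proofs} constructs the conserved densities and then proves, in this order, finiteness, existence and positivity of the conductivity.
\end{itemize}

\begin{notation}
The letters $C,c$ stand for positive finite constants that depend only on $V$ and $\beta$, unless other parameters have been fixed. Their values may change at each occurrence. We write $X_x$ for the translate of an operator $X$ by $x\in\mathbb Z$.
\end{notation}

\section{$C^\ast$--Dynamical System for the Interacting Chain}\label{setting}

\subsection{Fermions at Half Filling}

Let $a_x$, $x\in\mathbb Z$, generate the CAR algebra. Put $n_x:=a_x^*a_x$, $m_x:=n_x-1/2$ and
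\begin{equation}
h_x:=-a_{x-1}^*a_x-a_x^*a_{x-1}+Vm_{x-1}m_x\ ,\qquad V\in\mathbb R,\ |V|>2\ .
\end{equation}
The formal Hamiltonian $H=\sum_xh_x$ generates a group $\{\tau_t\}_{t\in\mathbb R}$ of automorphisms. In the terms of \cite{BP}, there is no disorder and the interaction is a finite--range density interaction. The current $I_x:=i[h_x,m_x]$ satisfies $\dot m_x=I_x-I_{x+1}$. We write $m:=m_0$ and $I:=I_0$.

Fix $\beta\in(0,\infty)$. The KMS state $\varrho$ is unique and is the limit of the local Gibbs states \cite{A69,A75}. The Jordan--Wigner transformation identifies even local observables with those of a chain of two--level systems. Our theorems involve only even observables, so from now on we work in the algebra $\mathcal U$ of that chain, with local subalgebras $\mathcal U_\Lambda$. The state is invariant under translations, under $n_x\mapsto1-n_x$ and under complex conjugation in the occupation basis. In particular, $\varrho(m)=\varrho(I)=0$.

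\subsection{Properties of the Equilibrium State}

Let $\mathcal A\subset\mathcal U$ be the algebra of operators whose distance to $\mathcal U_{[-r,r]}$ decays faster than every exponential in $r$. We use the following results of Araki \cite{A69}, see also \cite{BCP}.

\begin{itemize}
\item[(A1)] Let $H$ be a nearest--neighbor Hamiltonian with bounded terms and $z\in\mathbb C$. Then $\tau_z(\mathcal A)\subset\mathcal A$. If $W$ acts on two neighboring sites, then $\ee^{z(H+W)}\ee^{-zH}$ and its inverse belong to $\mathcal A$ and are holomorphic in $W$. The bounds depend on $|z|$ and on the norms of $W$ and of the terms of $H$, but not on the volume or on the dimensions of the sites.
\item[(A2)] There is $\xi_0\ge1$ such that, for $A\in\mathcal U_{\le0}$ and $B\in\mathcal U_{\ge r}$,
\[
|\varrho(AB)-\varrho(A)\varrho(B)|\le C\ee^{-r/\xi_0}\Vert A\Vert\Vert B\Vert\ .
\]
\item[(A3)] Let $\varrho_\gamma$ be the state with weight $\ee^{-\beta H+\gamma\sum m_x}$, $\gamma\in\mathbb R$. Its pressure $\mathrm P$ is real analytic in $(V,\gamma)$, and (A2) holds locally uniformly in $\gamma$. For exponentially localized $A$, the $\gamma$--derivatives of $\varrho_\gamma(A)$ are the summed truncated correlations of $A$ with the $m_x$.
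\end{itemize}

Removing the two boundary bonds of an interval $\Lambda$ and using (A1), we get for the restrictions of $\varrho$
\begin{equation}
C^{-1}\varrho_\Lambda\otimes\varrho_{\Lambda^c}\le\varrho\le C\varrho_\Lambda\otimes\varrho_{\Lambda^c}\ .\label{fact}
\end{equation}
The susceptibility $\chi:=\sum_x\varrho(mm_x)=\partial_\gamma^2\mathrm P|_{\gamma=0}$ is strictly positive. Otherwise, the variance of $\sum_x(1-|x|/\ell)_+m_x$ would be $O(1/\ell)$, contradicting (\ref{fact}) for $\Lambda=\{0\}$.

\subsection{Charge Transport Coefficients}

In the limit of large samples, the paramagnetic and diamagnetic coefficients of \cite{BP} become
\[
\Xi_{\mathrm p}(t):=\int_0^t\sum_x\varrho\big(i[I,\tau_{t'}(I_x)]\big)\dd t'\ ,\qquad
\Xi_{\mathrm d}:=\varrho(a_0^*a_1+a_1^*a_0)\ .
\]
Our sign convention is that $\Xi_{\mathrm d}$ is minus the kinetic energy per bond. With $\sigma(t):=\Xi_{\mathrm d}+\Xi_{\mathrm p}(t)$, the linear response current of a field $\mathcal E$ is
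\[
J(t):=\int_{-\infty}^t\sigma(t-t')\mathcal E(t')\dd t'\ .
\]
Let $\mu_0$ be the finite symmetric measure with $\mathrm{Re}\sum_x\varrho(I\tau_t(I_x))=\int\cos(t\nu)\mu_0(\dd\nu)$.

\begin{lemma}[Conductivity measure]\label{measure}
With $\mu(\dd\nu):=2\nu^{-1}\tanh(\beta\nu/2)\mu_0(\dd\nu)$, one has $\sigma(t)=\int\cos(t\nu)\mu(\dd\nu)$.
\end{lemma}

\begin{proof}
The KMS condition gives $\Xi_{\mathrm p}(t)=\int(\cos(t\nu)-1)\mu(\dd\nu)$. It remains to show that $\mu(\mathbb R)=\Xi_{\mathrm d}$. For $X:=\sum_x(\ell-|x|)_+m_x$, one computes $\varrho([X,[H,X]])=2\ell\,\Xi_{\mathrm d}$. By the KMS condition, this is the integral of $2\nu^{-1}\tanh(\beta\nu/2)$ against the symmetrized spectral measure of $\dot X$. Since $\dot X$ is a difference of two sums of $\ell$ consecutive currents, that measure divided by $2\ell$ converges weakly to $\mu_0$.
\end{proof}

\section{Ohm and Joule's Laws in the DC--Regime}\label{results}

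\begin{theorem}[DC--conductivity]\label{main}
For all $|V|>2$ and $\beta\in(0,\infty)$, the limit
\[
\DC:=\lim_{\eta\downarrow0}\int_0^\infty\ee^{-\eta t}\sigma(t)\dd t
\]
exists and $0<\DC<\infty$. Moreover, $\mu([-\nu,\nu])/(2\nu)\to\DC/\pi$ as $\nu\downarrow0$.
\end{theorem}

\begin{proof}
By Proposition \ref{exist}, the limit
\begin{equation}
2\chi D:=\lim_{t\to\infty}\int\frac{2(1-\cos(t\nu))}{t\nu^2}\mu_0(\dd\nu)\label{D}
\end{equation}
exists and is finite. Since $\eta/(\eta^2+\nu^2)=\eta^2\int_0^\infty\ee^{-\eta t}\nu^{-2}(1-\cos(t\nu))\dd t$, it follows that
\begin{equation}
\Sigma_0(\eta):=\int\frac{\eta}{\eta^2+\nu^2}\mu_0(\dd\nu)\to\chi D\quad\text{as }\eta\downarrow0\ .\label{Sigma0}
\end{equation}
Proposition \ref{pos} gives $D>0$. By Lemma \ref{measure}, the Laplace transform of $\sigma$ is $\Sigma(z)=\int z(z^2+\nu^2)^{-1}\mu(\dd\nu)$, and $\Sigma(\eta)=\beta\Sigma_0(\eta)+O(\eta)$. So $\DC=\beta\chi D$. The last assertion is Karamata's Tauberian theorem for Stieltjes transforms.
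\end{proof}

\begin{corollary}[Ohm's law, Joule's law and Einstein relation]\label{ohm}
Let $\mathcal E\in C_0^\infty(\mathbb R;\mathbb R)$ and let $J_\varepsilon$ be the response to the field $t\mapsto\mathcal E(\varepsilon t)$.\newline
\emph{(i)} As $\varepsilon\downarrow0$, $J_\varepsilon(t/\varepsilon)\to\DC\,\mathcal E(t)$ locally uniformly in $t$.\newline
\emph{(ii)} The work satisfies $\varepsilon\int\mathcal E(\varepsilon t)J_\varepsilon(t)\dd t\to\DC\int\mathcal E(t)^2\dd t$.\newline
\emph{(iii)} As $t\to\infty$, $(2\chi t)^{-1}\mathrm{Re}\sum_xx^2\varrho(m\tau_t(m_x))\to D=\DC/(\beta\chi)$.
\end{corollary}

\begin{proof}
The Laplace transform of $J_\varepsilon(\cdot/\varepsilon)$ is $\Sigma(\varepsilon z)$ times that of $\mathcal E$. The functions $z\mapsto\Sigma(\varepsilon z)$ are locally uniformly bounded on $\mathrm{Re}\,z>0$, and $|\Sigma(\varepsilon z)|\le2|z|^3\Sigma(\varepsilon)$ on $\mathrm{Re}\,z=1$. By Vitali's theorem they converge to $\DC$. Laplace inversion gives (i), hence (ii). The real part in (iii) is even in $t$ and, by the continuity equation, has second derivative $2\int\cos(t\nu)\mu_0(\dd\nu)$. So (iii) is (\ref{D}).
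\end{proof}

\section{Technical Proofs}\label{proofs}

\subsection{Quasi--Local Observables and Conservation Laws}

Let $(\mathcal H,\Omega)$ be the GNS space of $\varrho$, $\mathcal M:=\mathcal U''$, and $\mathcal L$ the Liouvillean. The vector $\Omega$ is separating, so a bounded sequence in $\mathcal M$ converges strongly as soon as it converges on $\Omega$. We write $\dot X=Y$ if $\tau_t(X)=X+\int_0^t\tau_{t'}(Y)\dd t'$ weakly. This derivative obeys the Leibniz rule.

For $\xi\ge\xi_0$, let $|X|_\xi$ be the infimum of all $M$ such that both $Y=X$ and $Y=X^*$ have the following properties:
\begin{itemize}
\item $\Vert Y\Vert\le M$, and $\Vert ZY\Omega\Vert\le M\Vert Z\Omega\Vert$ for all $Z\in\mathcal M$.
\item For each $r\ge0$, there is $Y^{(r)}\in\mathcal U_{[-r,r]}$ with $\Vert Y^{(r)}\Vert\le M$ and $\Vert(Y-Y^{(r)})\Omega\Vert\le M\ee^{-r/\xi}$.
\end{itemize}
Let $\mathcal Q$ be the set of $X\in\mathcal M$ with $|X|_\xi<\infty$ for some $\xi$. It contains $\mathcal A$, by (A1) and the KMS condition. Writing $XY-X^{(r)}Y^{(r)}=(X-X^{(r)})Y+X^{(r)}(Y-Y^{(r)})$, we get $|XY|_\xi\le2|X|_\xi|Y|_\xi$. Also, $|X_x|_\xi\le\ee^{|x|/\xi}|X|_\xi$.

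Replacing each factor by a local approximant and applying (A2) across the largest gap, we bound the ordered cumulants of order $n\le8$:
\begin{equation}
|\varrho^{\mathrm c}(X^1_{x_1},\dots,X^n_{x_n})|\le C\ee^{-c\,\mathrm{diam}\{x_i\}/\xi}\prod_i|X^i|_\xi\ .\label{cum}
\end{equation}
In particular, the \emph{extensive} form $\langle X,Y\rangle_{\mathrm{ex}}:=\sum_x\varrho^{\mathrm c}(X^*,Y_x)$ is well defined and positive, and
\begin{equation}
\en X^2\le C\xi\Vert X\Omega\Vert\,|X|_\xi\ .\label{ex}
\end{equation}
We write $X\simeq Y$ if $\en{X-Y}=0$, as for instance $X\simeq X_1$. By Lieb--Robinson bounds, the form extends to time--evolved operators. It is $\tau$--invariant. Hence the seminorm $N_t(X):=t^{-1/2}\en{\int_0^t\tau_{t'}(X)\dd t'}$ satisfies
\begin{equation}
N_t(X)\le t^{1/2}\en X\ ,\qquad N_t(\dot X)\le2t^{-1/2}\en X\ .\label{N}
\end{equation}
The integral in (\ref{D}) equals $N_t(I)^2$.

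\begin{lemma}[Bilinear sums]\label{bil}
Let $\varrho(u)=\varrho(v)=0$ and $|u|_\xi,|v|_\xi\le M$. Let $\phi:\mathbb Z\to\mathbb R$ have finite support, contained in $r\ge0$ or in $r\le0$, and total variation $\mathrm{TV}(\phi)$. Then
\[
\en{\textstyle\sum_r\phi(r)uv_r}^2\le\Vert\phi\Vert_2^2\,\en u^2\en v^2+C\xi^3M^4\,\mathrm{TV}(\phi)^2\ .
\]
\end{lemma}

\begin{proof}
The left side is the sum over $x,r,r'$ of $\phi(r)\phi(r')$ times
\[
\varrho(u^*u_x)\varrho(v_r^*v_{x+r'})+\varrho(v_r^*u_x)\varrho(u^*v_{x+r'})+\varrho^{\mathrm c}(v_r^*,u^*,u_x,v_{x+r'})\ .
\]
As $r$ and $r'$ have the same sign, the last two terms decay exponentially in $|x|+|r|+|r'|$. They contribute at most $C\xi^3M^4\Vert\phi\Vert_\infty^2$. For the first term, use $|\sum_r\phi(r)\phi(r+y)-\Vert\phi\Vert_2^2|\le|y|\,\mathrm{TV}(\phi)^2$.
\end{proof}

A \emph{conservation law} is a pair $\mathsf u=(u,j^u)$ in $\mathcal Q$ with $\dot u=j^u-j^u_1$. It is \emph{centered} if $\varrho(u)=\varrho(j^u)=0$. We put $|\mathsf u|_\xi:=|u|_\xi+|j^u|_\xi$. Examples are $\mathsf m:=(m,I)$, $\mathsf1:=(\mathbf 1,0)$ and $\nabla F:=(F-F_1,\dot F)$. Define
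\[
T_r(\mathsf u,\mathsf v):=j^uv_r-uj^v_{r+1}\ ,\qquad
\T(\mathsf u,\mathsf v):=\tfrac12\big(T_0(\mathsf u,\mathsf v)-T_0(\mathsf v,\mathsf u)\big)\ .
\]
The bracket $\T$ is bilinear and antisymmetric. The Leibniz rule gives
\begin{equation}
T_r-T_{r-1}\simeq\partial_t(uv_r)\ ,\quad\T(\mathsf u,\mathsf1)\simeq j^u\ ,\quad\T(\nabla F,\mathsf v)\simeq\tfrac12\partial_t(Fv+vF_1)\ .\label{rules}
\end{equation}

\begin{lemma}[Point splitting]\label{split}
Let $\mathsf u,\mathsf v$ be centered, with $|\mathsf u|_\xi,|\mathsf v|_\xi\le M$. Put $\mathcal D:=\en{j^u}^2\en v^2+\en u^2\en{j^v}^2$ and, for $\ell>0$,
\[
B:=\tfrac12\sum_{r\ge1}(1-r/\ell)_+(uv_r-vu_r)\ .
\]
Then $\en{\T(\mathsf u,\mathsf v)+\dot B}^2\le C\mathcal D/\ell+C\xi^3M^4/\ell^2$. Moreover, for all $\lambda,t>0$,
\[
N_t(\T(\mathsf u,\mathsf v))^2\le C\big(\lambda\en u^2\en v^2+\mathcal D/\lambda+\xi^3M^4(1+\lambda^{-2})/t\big)\ .
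\]
\end{lemma}

\begin{proof}
Let $\phi(r):=(1-r/\ell)_+-(1-(r+1)/\ell)_+$ for $r\ge0$. By (\ref{rules}),
\[
\T(\mathsf u,\mathsf v)+\dot B\simeq\tfrac12\sum_{r\ge0}\phi(r)\big(T_r(\mathsf u,\mathsf v)-T_r(\mathsf v,\mathsf u)\big)\ .
\]
Apply Lemma \ref{bil} to this sum and to $B$. For the last bound, take $\ell=\lambda t$ and use (\ref{N}).
\end{proof}

\subsection{The Carrier}

Write $V=-(q+q^{-1})$ with $q$ real and $0<|q|<1$. The \emph{carrier} of capacity $s\in\mathbb N$ has the basis $|0\rangle,\dots,|s\rangle$, matrix units $E_{ij}$ and \emph{load} $k:=\sum_iiE_{ii}$. For $z_\pm\in\mathbb C\setminus\{0\}$, let
\begin{gather*}
S|i\rangle:=\varsigma_i|i-1\rangle\ ,\qquad\varsigma_i:=\sqrt{(1-q^{2i})(1-q^{2(s+1-i)})}\ ,\\
\alpha(k):=z_-q^k+z_+q^{s+1-k}\ ,\qquad\omega(k):=-z_-^{-1}q^{k+1}-z_+^{-1}q^{s-k}\ ,\\
2\alpha'(k):=\alpha(k+1)-\alpha(k-1)\ ,\qquad2\omega'(k):=\omega(k-1)-\omega(k+1)\ .
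\end{gather*}
On the carrier and one site, in the basis $n=0,1$ of the site, define
\[
L:=\begin{pmatrix}\alpha&S^*\\S&\omega\end{pmatrix},\qquad L':=\begin{pmatrix}\alpha'&0\\0&\omega'\end{pmatrix}.
\]
This is the higher--spin Lax operator \cite{KR}. It satisfies Sutherland's equation \cite{Su}
\begin{equation}
[h_x,L_xL_{x-1}]=L_xL'_{x-1}-L'_xL_{x-1}\ .\label{suth}
\end{equation}
To check it, write out the sixteen entries with respect to the two sites. The eight entries linear in $S$ or $S^*$ reduce to $f(k+1)+f(k-1)=(q+q^{-1})f(k)$ for $f=\alpha,\omega$. The two diagonal entries with one particle reduce to $[S,S^*]=\omega\alpha'-\omega'\alpha$, where both sides equal $(1-q^2)(q^{2k}-q^{2s-2k})$. The other entries vanish.

The operator $L$ conserves $p:=k+n$. For $|z_\pm|=1$, its matrix in the basis $|p,0\rangle,|p-1,1\rangle$ is
\[
\begin{pmatrix}\alpha(p)&\varsigma_p\\\varsigma_p&-\overline{\alpha(p)}\end{pmatrix},\qquad|\alpha(p)|^2+\varsigma_p^2=|z_-+z_+q^{s+1}|^2\ ,
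\]
the sectors $p=0$ and $p=s+1$ being one--dimensional. So $R:=L/|z_-+z_+q^{s+1}|$ is unitary. In the same basis one sees that $L^{-1}L'$ is self--adjoint up to a scalar, and bounded uniformly in $s$.

By (\ref{suth}),
\[
\tilde h_x:=L_x^{-1}h_xL_x+L_x^{-1}L_x'=L_{x-1}h_xL_{x-1}^{-1}+L'_{x-1}L_{x-1}^{-1}\ .
\]
Therefore, the Hamiltonians $H_x:=H+\tilde h_x-h_x$, in which the carrier is an impurity on one bond, satisfy
\begin{equation}
R_xH_xR_x^*=H_{x+1}\ .\label{move}
\end{equation}
Put $U_{y,x}:=R_{x-1}\cdots R_y$. Let $\E$ be the normalized partial trace over the carrier, $\tilde\varrho:=\varrho\circ\E$ and $\Vert X\Vert_2:=\tilde\varrho(X^*X)^{1/2}$. By (A1), the Gibbs weights of $H_x$ and $H$ are comparable as positive operators. With (\ref{move}) this gives, uniformly in $s,x,y$,
\begin{equation}
C^{-1}\tilde\varrho\le\tilde\varrho(U_{y,x}^*\,\cdot\,U_{y,x})\le C\tilde\varrho\ .\label{quasi}
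\end{equation}

The memory of the initial state of the carrier is measured by
\[
\epsilon_n:=\max_{i,j}\Vert(1-\E)(U_{-n,0}^*E_{ij}U_{-n,0})\Vert_2\ .
\]
Write the operator inside the norm as $\sum E_{i'j'}X^{i'j'}$. Then $\Vert X^{i'j'}\Omega\Vert\le\sqrt{s+1}\,\epsilon_n$ and, for $y<-n$,
\begin{equation}
U_{y,0}^*E_{ij}U_{y,0}=\E(U_{-n,0}^*E_{ij}U_{-n,0})+\sum_{i',j'}(U_{y,-n}^*E_{i'j'}U_{y,-n})X^{i'j'}\ .\label{mem}
\end{equation}
Applying $1-\E$ and (\ref{fact}), we obtain
\begin{equation}
\epsilon_{n+n'}\le Cs^3\epsilon_n\epsilon_{n'}\ .\label{submult}
\end{equation}

\begin{lemma}[Carrier coming from infinity]\label{hat}
Let $|z_\pm|=1$ and assume that $\epsilon_n\le Cs^3\ee^{-n/\xi}$. For $A$ acting on the carrier and the sites $-2,\dots,2$, the strong limit $\hat A:=\lim_{y\to-\infty}U_{y,0}^*AU_{y,0}$ exists and belongs to $\mathcal M$.\newline
\emph{(i)} The map $A\mapsto\hat A$ is a $\ast$--homomorphism, $|\hat A|_\xi\le Cs^C\Vert A\Vert$, and $\varrho(\hat E_{ii})\le C/s$.\newline
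\emph{(ii)} If $A$ acts on the carrier and the site $0$, then $\partial_t\hat A=(i[H_0,A])^\wedge$.\newline
\emph{(iii)} If $\partial$ is the derivative along a curve in $|z_\pm|=1$, then $(-iR_0^*\partial R_0)^\wedge$ is a conserved density with current $(\mathrm{Re}\,\partial\tilde h_0)^\wedge$.
\end{lemma}

\begin{proof}
For matrix units, (\ref{mem}) gives convergence and the local approximants. Two applications of (\ref{quasi}) give $\Vert ZU_{y,0}^*E_{ij}U_{y,0}\Vert_2\le C\Vert Z\Vert_2$, and one gives $\varrho(\hat E_{ii})\le C/s$. For general $A$, expand $U_{-2,0}^*AU_{-2,0}$ in matrix units with local coefficients. This proves (i).

By (\ref{move}), $U_{y,0}^*[H_0,A]U_{y,0}=[H+\tilde h_y-h_y,U_{y,0}^*AU_{y,0}]$. The commutator with $\tilde h_y-h_y$ tends to zero strongly, because $U_{y,0}^*AU_{y,0}$ is asymptotically an operator on the sites to the right of $y$. This proves (ii).

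Finally, differentiating (\ref{move}) gives $i[H_0,-iR_0^*\partial R_0]=\partial\tilde h_0-R_0^*(\partial\tilde h_1)R_0$. Taking self--adjoint parts, we get (iii).
\end{proof}

\subsection{Loss of Memory}

Until Section \ref{sectpos}, $z_\pm=1$ and $s$ is large. Then $R=R^*$. We regard the occupations of the sites before and after the action of $U_{y,x}$ as \emph{input} and \emph{output} strings. The \emph{sum} of a string is $\sum(2n_x-1)$, and its \emph{rise} is the largest sum of a substring.

The sum of $n$ consecutive sites has a symmetric distribution, variance $4\chi n+O(1)$ and fourth moment $O(n^2)$. By the Paley--Zygmund inequality, for large $n$,
\begin{equation}
\varrho(\text{sum of $n$ sites}\le-c\sqrt n)\ge c\ .\label{PZ}
\end{equation}

At each step the load changes by $0$ or by $2n-1$. Given a depth $w$, let $\tilde R$ be obtained from $R$ by replacing its block in each sector $w<p\le s-w$ by the exact exchange of the two basis vectors. Then $\Vert R-\tilde R\Vert\le C|q|^w$. Under $\tilde R$, the load changes by exactly $2n-1$ whenever $w<k<s-w$. Considering the last time at which $k\le w$, we obtain the following rule.

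\begin{itemize}
\item[(R)] Let the input have rise at most $v$, and let the initial load $k_0$ satisfy $k_1:=\max(k_0,w+1)+v<s-w$. Under $\tilde R$, the load never exceeds $k_1$, and its final value is at most $\max(k_0+\text{sum},\,w+1+v)$.
\end{itemize}

\begin{proposition}[Loss of memory]\label{forget}
For large $s$, $\epsilon_n\le Cs^3\ee^{-n/\xi_s}$ with $\xi_s:=\exp(Cs^{2/3})$.
\end{proposition}

\begin{proof}
Let $w:=\lceil s^{2/3}\rceil$. In this proof, $\approx$ means equality up to $\ee^{-cw}$ in operator norm. On at most $s^2$ sites, $R$ and $\tilde R$ can be interchanged within this error.

\emph{Step 1: Resetting the carrier.} For a fixed input and initial load, different histories of the load give orthogonal outputs. So the load follows a classical Markov chain. On an empty site it never increases, and if it is positive it decreases with probability at least $c$. Hence there is $r\le Cw$ such that the string $0^r$ lowers the load by $10w$, or down to $0$, up to an amplitude $\ee^{-cw}$.

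Call $0^r\mathbf n0^r$ a \emph{slide} if $\mathbf n$ has sum at most $-s$ and rise at most $7w$. The first run of zeros brings the load down to $s-10w$ or less. By (R), $\mathbf n$ brings it down to $8w+1$ or less, and the last run empties the carrier. So if $Q$ projects onto slides of a fixed length at most $s^2$, and $U$ is the product of the $R_x$ over these sites, then
\begin{equation}
UQ\approx E_{00}UQ\ ,\qquad U^*Q\approx E_{00}U^*Q\ .\label{reset}
\end{equation}
The second relation holds because $U^*$ is the same product in the opposite order, and a reversed slide is a slide.

\emph{Step 2: A window that erases the memory.} Let $\mathbf n,\mathbf n'$ range over strings made of $\lceil s/(c\sqrt w)\rceil\le Cw$ blocks of length $w$, each block having sum at most $-c\sqrt w$, with $c$ as in (\ref{PZ}). Such strings have sum at most $-s$ and rise at most $w$. Consider two adjacent intervals, with projections $P'$ onto the strings $0^r\mathbf n0^r$ and $P''$ onto the strings $0^r\mathbf n'0^r0^r$. Let $U',U''$ be the corresponding products of the $R_x$, and $P:=P'P''$. By (\ref{fact}) and (\ref{PZ}), $\varrho(P)\ge\ee^{-Cw}$.

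Suppose that the carrier enters the second interval empty. By (R), its load stays at most $2w+1$, and it is empty again before the last run. The sum of an output substring is the sum of the input substring minus twice the change of the load. So the output is a slide, that is, $U''E_{00}P''\approx QU''E_{00}P''$.

Let $X$ be a contraction acting on the carrier and on the sites to the right of the window. It commutes with $Q$. By (\ref{reset}),
\[
U''^*XU''E_{00}P''\approx E_{00}X'P''\ ,\qquad X':=\langle0|U''^*QXU''|0\rangle\ .
\]
The operator $X'$ commutes with $U'$, and $U'P'\approx E_{00}U'P'$. Therefore,
\[
U'^*U''^*XU''U'P\approx X'P\ .
\]
The right side acts neither on the carrier nor to the left of the window. Consequently, with $Y:=|(1-\E)(U_{-n,0}^*E_{ij}U_{-n,0})|^2$, we have $\Vert P_xYP_x\Vert\le\ee^{-cw}$ for every translate $P_x$ supported in $[-n,0)$.

\emph{Step 3: Averaging over the position of the window.} Put $Z:=P\tau_{i\beta}(P)/\varrho(P)$. By the KMS condition, $\varrho(Z)=1$ and
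\[
\tilde\varrho(YZ_x)=\tilde\varrho(P_xYP_x)/\varrho(P)\le\ee^{-cw}\ .
\]
The projection $P$ is a product of $O(w)$ functions of the particle number of an interval. Each factor commutes with all terms of $H$ except two. By (A1), $\Vert Z\Vert\le\ee^{Cw}$, and $Z$ is within $\ee^{Cw-l}$ of an operator supported at distance at most $l$ from the window.

By (A2), the average $\bar Z$ of $\lfloor n/2\rfloor$ consecutive translates satisfies $\Vert(\bar Z-1)\Omega\Vert\le\ee^{Cw}n^{-1/2}$. As $\Vert Y\Vert\le4$, we get for $n\ge2s^2$
\[
\epsilon_n^2\le\ee^{-cw}+4\ee^{Cw}n^{-1/2}\ .
\]
This is at most $\ee^{-cw/2}$ for some $n\le\ee^{Cw}$. Iterating (\ref{submult}) completes the proof.
\end{proof}

\subsection{Two Species that Do Not Cross}

Apply Lemma \ref{hat} (iii) to the phases of $z_-$ and $z_+$ at $z_\pm=1$, and change the sign of the second law. The normalization of $R$ is stationary at this point. We obtain conservation laws $\mathsf b_s^\pm=(b^\pm,j^\pm)$ with
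\begin{equation}
b^-=\Big(\frac{q^{p}R_0}{1+q^{s+1}}\Big)^{\wedge},\qquad b^+=-\Big(\frac{q^{s+1-p}R_0}{1+q^{s+1}}\Big)^{\wedge}\ .\label{b}
\end{equation}
The operators defining $j^\pm$ are self--adjoint and purely imaginary, so $\varrho(j^\pm)=0$.

Each of $b^-,j^-,j_1^-$ is of the form $\hat A$ with $\Vert AE_{ii}\Vert+\Vert E_{ii}A\Vert\le C|q|^i$. The same holds for $b^+,j^+,j^+_1$ with $|q|^{s-i}$. Thus $\mathsf b_s^-$ lives where the carrier is almost empty, and $\mathsf b_s^+$ where it is almost full.

In each sector, $n+RnR-1=-(q^p+q^{s+1-p})R/(1+q^{s+1})$. Since $R$ conserves $k+n$, this means that $b^+-b^-=2m+\hat k-\hat k_1$. Two currents of the same density differ by a translation invariant element of $\mathcal Q$, which is a scalar by (\ref{cum}). Hence
\begin{equation}
\mathsf b_s^+-\mathsf b_s^-=2\mathsf m+\nabla\hat k\ .\label{diff}
\end{equation}
In particular, $b^+$ and $b^-$ have the same mean $\bar b_s$.

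\begin{lemma}[Density of the two species]\label{dens}
As $s\to\infty$, $s\bar b_s\to2\chi$.
\end{lemma}

\begin{proof}
Let $d:=b^+-b^-$. By Lemma \ref{hat} (i), each value of $p$ has probability $O(1/s)$, so $\Vert d\Omega\Vert^2\le C/s$. As $\varrho(\hat k_1^2)=\varrho(\hat k^2)$ and $\hat k_1-\hat k=2m-d$,
\[
2\,\mathrm{Re}\,\varrho((\hat k+\hat k_1)m)=\mathrm{Re}\,\varrho((\hat k+\hat k_1)d)\ .
\]
By (\ref{b}), the right side is $2s\bar b_s+O(1/s)$. On the left, insert $\hat k=\hat k_{-r}+\sum_{-r\le y<0}(2m_y-d_y)$ with $r:=\lceil\log^2s\rceil$. The operator $\hat k_{-r}$ is supported to the left of $-r$, so by (A2) the left side is $4\chi+O(s\ee^{-r/\xi_0}+rs^{-1/2})$.
\end{proof}

\begin{proposition}[No crossing]\label{cross}
For large $s$ and $s'\in\{s,s+1\}$,
\[
\en{\T(\mathsf b_s^+,\mathsf b_{s'}^-)}\le\ee^{-cs}\ .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: Infinite capacity.} Let $R^\infty$ be the unitary with entries $R^\infty_{00}=q^k$, $R^\infty_{11}=-q^{k+1}$ and $R^\infty_{10}=(R^\infty_{01})^*:|i\rangle\mapsto\sqrt{1-q^{2i}}\,|i-1\rangle$. Let $U^\infty$ be its product over an interval. Transposition on the carrier gives
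\[
(R^\infty_{n'n})^{\mathrm t}=(-q)^{n+n'-1}R^\infty_{1-n',1-n}\ .
\]
So, on inputs of sum $\Delta$, the operator $\langle j|U^\infty|i\rangle$ is $(-q)^{\Delta+i-j}$ times a block of the unitary product in reversed order, with all occupations complemented. Its norm is therefore at most $|q|^{\Delta+i-j}$.

\emph{Step 2: The load follows the input.} Let $w:=\lfloor s/20\rfloor$ and $n:=\lceil Cs^3\rceil$. Consider the sums of the input over $[y,0)$ for $y=-1,\dots,-n$. Let $P^+$ be the event that they reach $4w$ before $-4w$, $P^-$ the opposite event, and $P^0$ the event that they reach neither value. By (\ref{PZ}) and (\ref{fact}), applied to blocks of length $O(s^2)$, $\varrho(P^0)\le\ee^{-s}$. We claim that, for both capacities and all $y'\le-n$,
\begin{equation}
\Vert1(k\le w)U_{y',0}P^+\Vert\le\ee^{-cs}\ .\label{track}
\end{equation}
At the cost of a polynomial factor, we may fix the point $y$ at which $4w$ is reached, the load $k_0$ at $y$, and the final load. We may also use $\tilde R$ on $[y,0)$. On this interval the input has sum $4w$, its initial substrings have non--negative sums, and all its substrings have sums of modulus less than $8w$.

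If $k_0>w$, the load follows the input, and so stays above $w$, until it comes within $w$ of the capacity. From there it can fall by at most $8w+1$. So it never returns to $w$.

If $k_0\le w$, then by (R) the load stays at most $9w+1$. In these sectors, $\tilde R$ is within $C|q|^w$ of $R^\infty$. By Step 1, a final load of at most $w$ has amplitude at most $|q|^{3w}$. This proves (\ref{track}).

The map $k\mapsto s-k$, $n\mapsto1-n$ turns $R$ into $-(1-2n)R(1-2n)$. So (\ref{track}) also holds for $1(k\ge s-w)$ and $P^-$.

\emph{Step 3: Conclusion.} Let $\Pi^+:=1(\hat k\ge s-w)$ for the capacity $s$, and $\Pi^-:=1(\hat k\le w)$ for the capacity $s'$. Step 2 gives $\Vert\Pi^+P^-\Vert+\Vert\Pi^-P^+\Vert\le\ee^{-cs}$.

Every term of $\T(\mathsf b_s^+,\mathsf b^-_{s'})$ is a product of a $+$ factor and a $-$ factor. Up to $C|q|^w$, we may insert $\Pi^+\Pi^-$ or $\Pi^-\Pi^+$ between them. Between these two projections, insert $P^++P^-+P^0$. The terms with $P^\pm$ are small in norm. The term with $P^0$, applied to $\Omega$, has norm at most $Cs^C\Vert P^0\Omega\Vert$ by Lemma \ref{hat} (i). Now use (\ref{ex}) and $\xi_s=\ee^{o(s)}$.
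\end{proof}

\subsection{Finiteness of the Conductivity}

Define the centered conservation laws
\[
\mathsf c_s:=\mathsf b_s^-/\bar b_s-\mathsf1\ ,\qquad\mathsf c_s^+:=\mathsf b_s^+/\bar b_s-\mathsf1\ ,\qquad\mathsf d_s:=\mathsf c_{s+1}-\mathsf c_s\ .
\]
By Lemmata \ref{hat} and \ref{dens}, their norms $|\cdot|_{\xi_{s+1}}$ and $\en\cdot$ are at most $\ee^{o(s)}$.

\begin{proposition}[The current as a bracket]\label{finite}
For large $s$,
\[
\limsup_{t\to\infty}N_t\big(I+\T(\mathsf m,\mathsf c_s)\big)\le C\ee^{-cs}\ .
\]
In particular, $\sup_tN_t(I)<\infty$ and $\mu_0(\{0\})=0$.
\end{proposition}

\begin{proof}
By antisymmetry and (\ref{diff}),
\[
\T(\mathsf b_s^+,\mathsf b_s^-)=\bar b_s\,\T(2\mathsf m+\nabla\hat k,\mathsf1+\mathsf c_s)\ .
\]
Also, $\T(\mathsf1+\mathsf c_s^+,\mathsf d_s)$ is a combination of $\T(\mathsf b_s^+,\mathsf b_s^-)$ and $\T(\mathsf b_s^+,\mathsf b_{s+1}^-)$. So (\ref{rules}) and Proposition \ref{cross} give, for some $c_1>0$,
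\begin{equation}
\en{I+\T(\mathsf m,\mathsf c_s)-\dot F^s}\le\ee^{-c_1s}\ ,\qquad\en{j^{d_s}-\T(\mathsf c_s^+,\mathsf d_s)}\le\ee^{-c_1s}\ ,\label{key}
\end{equation}
where $F^s$ and $\dot F^s$ have norms $|\cdot|_{\xi_{s+1}}$ at most $\ee^{o(s)}$.

We first use (\ref{key}) to make the currents of $\mathsf m$ and $\mathsf d_s$ small. Put $\ell_s:=\ee^{c_1s/20}$, which exceeds $\xi_{s+1}$ for large $s$. Apply the first part of Lemma \ref{split}, with $\ell=\ell_s$, to both brackets in (\ref{key}). It gives operators $G,G'$ such that
\[
\en{I-\dot G}^2+\en{j^{d_s}-\dot G'}^2\le\ee^{o(s)}/\ell_s\ .
\]
The norms $|\cdot|_{\ell_s}$ of $G,G',\dot G,\dot G'$ are at most $\ell_s\ee^{o(s)}$.

The laws $\tilde{\mathsf m}:=\mathsf m-\nabla G$ and $\tilde{\mathsf d}:=\mathsf d_s-\nabla G'$ thus have small currents, and their densities have the same extensive norms as before. By (\ref{rules}) and (\ref{ex}), $\T(\mathsf m,\mathsf d_s)\simeq\T(\tilde{\mathsf m},\tilde{\mathsf d})+\dot G''$ with $\en{G''}^2\le\ell_s^5\ee^{o(s)}$. The second part of Lemma \ref{split}, with $\lambda=\ell_s^{-1/2}$, now yields
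\begin{equation}
N_t(\T(\mathsf m,\mathsf d_s))^2\le\ee^{o(s)}\big(\ell_s^{-1/2}+\ell_s^8/t\big)\ ,\qquad t>0\ .\label{incr}
\end{equation}

Let $s_1:=\lceil c_1^{-1}\log t\rceil$ and write $\mathsf c_s=\mathsf c_{s_1}-\sum_{s\le s'<s_1}\mathsf d_{s'}$. By (\ref{key}) and (\ref{N}), $N_t(I+\T(\mathsf m,\mathsf c_{s_1}))\le t^{-1/2+o(1)}$. By (\ref{incr}), the increments contribute at most
\[
\sum_{s'\ge s}\ee^{o(s')}\ell_{s'}^{-1/4}+t^{-3/10+o(1)}\ .
\]
This proves the first assertion. For fixed $s$, $N_t(\T(\mathsf m,\mathsf c_s))$ is bounded as $t\to\infty$, by Lemma \ref{split} with $\lambda=1$.
\end{proof}

\subsection{Existence of the Conductivity}

For centered $X\in\mathcal Q$ and $f\in C_0^\infty(\mathbb R)$, define the fluctuation field
\[
X(f):=t^{-1/2}\sum_xf(x/t)X_x\ .
\]
By (\ref{cum}), moments of such fields up to order $8$ are bounded in $t$, and fourth moments obey Wick's rule as $t\to\infty$.

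We need their evolution over a time $t$. Projection onto conserved quantities at this scale is the subject of \cite{Do2}. We give a direct proof of the stronger form needed here, using an averaging argument as in \cite{Ku}. Let $\mathcal F$ denote the Fourier transform.

\begin{lemma}[Euler scale]\label{euler}
There are a Hilbert space $\mathfrak E$, a bounded self--adjoint operator $\mathsf A$ on it, and a linear map $X\mapsto[X]\in\mathfrak E$ on centered elements of $\mathcal Q$, with $\langle[X],[Y]\rangle=\langle X,Y\rangle_{\mathrm{ex}}$. For every centered conserved density $u$, the following holds as $t\to\infty$.\newline
\emph{(i)} $\varrho\big(X(g)^*\tau_t(u(f))\big)\to\frac1{2\pi}\int\overline{\mathcal Fg}\,\mathcal Ff\,\langle[X],\ee^{i\kappa\mathsf A}[u]\rangle\dd\kappa$.\newline
\emph{(ii)} For each $\varepsilon>0$, there is a finite sum $Y=\sum_iX^i(f_i)$, with $X^i$ and $f_i$ independent of $t$, such that $\limsup\Vert(\tau_t(u(f))-Y)\Omega\Vert\le\varepsilon$.\newline
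\emph{(iii)} $\Vert(\tau_t(m(f))-m(f))\Omega\Vert\to0$.
\end{lemma}

\begin{proof}
\emph{Step 1: Projections onto half--lines.} Let $\Pi_x$ project onto the closure of $\mathcal U_{\ge x}\Omega$. Let $H':=H-h_0$, with dynamics $\tau'$. Let $\varrho_-$ be the KMS state of its left half, used as a partial expectation $\mathcal U\to\mathcal U_{\ge0}$.

The state $\varrho$ is proportional to $A\mapsto\varrho'(AE)$, where $\varrho'$ is the product KMS state of $H'$ and
\[
E:=\ee^{-\beta H}\ee^{\beta H'}=\tau'_{i\beta/2}(F^*F)\ ,\qquad F:=\ee^{-\beta H/2}\ee^{\beta H'/2}\ .
\]
The element $\varrho_-(F^*F)\in\mathcal A$ is bounded below, so its inverse is in $\mathcal A$. By (A1), $\varrho_-(E)=\tau'_{i\beta/2}(\varrho_-(F^*F))$ is invertible in $\mathcal A$ too. Testing against $\mathcal U_{\ge0}\Omega$ shows that
\[
\Pi_0A\Omega=\varrho_-(AE)\varrho_-(E)^{-1}\Omega\ .
\]
Hence $\Pi_x$ preserves $\mathcal A\Omega$, and $\Pi_xA\Omega=A'\Omega$ with $A'\in\mathcal U_{\ge x}$ and $\Vert A'\Vert\le C\Vert A\Vert$.

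Put $P_x:=\Pi_x-\Pi_{x+1}$. Apply (A2) to $\Vert\Pi_xA\Omega\Vert^2=\varrho(A'^*A)$, with $A$ a local approximant. It follows that $\Vert P_xX\Omega\Vert$ decays exponentially in $|x|$ for every centered $X\in\mathcal Q$.

Let $\mathfrak E:=P_0\mathcal H$, and let $\mathsf T$ be the unitary translation. The transform $\psi\mapsto\sum_x\ee^{-ipx}\mathsf T^{-x}P_x\psi$ identifies $\Omega^\perp$ with $L^2([-\pi,\pi],\dd p/2\pi;\mathfrak E)$. The transform $\check X(p)$ of $X\Omega$ is continuous in $p$. We set $[X]:=\check X(0)$.

\emph{Step 2: The Liouvillean is tridiagonal.} For $A\in\mathcal A\cap\mathcal U_{\ge x}$, all terms of $[H,A]$ lie in $\mathcal U_{\ge x}$ except $[h_x,A]\in\mathcal U_{\ge x-1}$. Moreover, $\Vert[h_x,A]\Omega\Vert\le C\Vert A\Omega\Vert$. So, on the core $\mathcal A\Omega$, $W_x:=(1-\Pi_x)\mathcal L\Pi_x$ is bounded and equals $P_{x-1}W_xP_x$.

With $W:=\sum_xW_x$, the operator $\mathcal L-W-W^*$ commutes with all $\Pi_x$. Therefore $\mathcal L$ acts fiberwise, as
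\[
\mathcal L(p)=\mathcal L(0)+p\mathcal L_1+O(p^2)\ ,
\]
where $\mathcal L_1$ and the remainder are bounded. Let $\Pi$ project onto $\ker\mathcal L(0)$, and put $\mathsf A:=\Pi\mathcal L_1\Pi$.

\emph{Step 3: Averaging.} Fix $\kappa$ and let $p=\kappa/t$. If $\Pi\psi=0$, then
\begin{equation}
\sup_{t''\le t}\Big\Vert\frac1t\int_0^{t''}\ee^{it'\mathcal L(p)}\psi\,\dd t'\Big\Vert\to0\ .\label{avg}
\end{equation}
Indeed, it suffices to check this for $\psi=\mathcal L(0)\phi=\mathcal L(p)\phi+O(1/t)$.

If $\Pi\psi=\psi$, Duhamel's formula gives
\[
(\ee^{it\mathcal L(p)}-\ee^{i\kappa\mathsf A})\psi=\frac{i\kappa}t\int_0^t\ee^{i(t-t')\mathcal L(p)}(1-\Pi)\mathcal L_1\ee^{i\kappa\mathsf At'/t}\psi\,\dd t'+O(1/t)\ .
\]
This tends to zero, by (\ref{avg}) and approximation by step functions of $t'/t$.

The continuity equation reads $i\mathcal L(p)\check u(p)=(1-\ee^{-ip})\check j^u(p)$, so $\Pi[u]=[u]$. After rescaling $p=\kappa/t$, the vector $\tau_t(u(f))\Omega$ thus converges in $L^2(\dd\kappa/2\pi;\mathfrak E)$ to $\mathcal Ff(\kappa)\ee^{i\kappa\mathsf A}[u]$. This gives (i).

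By Step 1, the vectors $[X]=X\Omega\in P_0\mathcal A\Omega$ are dense in $\mathfrak E$. This gives (ii). Finally, $\Pi[I]=0$ by Proposition \ref{finite}. So (iii) follows from (\ref{avg}) and the continuity equation.
\end{proof}

\begin{lemma}[Evolution of bilinear sums]\label{wick}
Fix a large $s$ and let $u$ be the density of $\mathsf c_s$. For a real function $K$ of bounded variation and compact support, put $B_K:=\sum_rK(r/t)mu_r$. Then
\[
\lim_{t\to\infty}\frac1t\en{\tau_t(B_K)-B_K}^2=\frac\chi\pi\int|\mathcal FK(\kappa)|^2\langle[u],(1-\cos(\kappa\mathsf A))[u]\rangle\dd\kappa\ .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{bil}, $\limsup t^{-1}\en{B_K}^2\le C\Vert K\Vert_2^2$. We may thus assume that $K(r)=\int f(x)g(x+r)\dd x$ with real $f,g\in C_0^\infty$. We may then replace $B_K$ by $W:=\mathbf m\mathbf u$, where $\mathbf m:=m(f)$ and $\mathbf u:=u(g)$.

Let $W'=\mathbf m'\mathbf u'$ be the translate of $W$ by $x$. In $t^{-1}\langle W,\tau_tW\rangle_{\mathrm{ex}}$, the terms with $|x|\ge Ct$ are negligible by Lieb--Robinson bounds and (A2). The other terms are bounded. So it suffices to compute $\varrho(W^*\tau_t(W'))$ when $x/t$ converges.

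Let $\mathcal J$ be the modular conjugation and $\tilde W:=\mathcal JW^*\mathcal J\in\mathcal M'$. Then $\tilde W\Omega=\ee^{-\beta\mathcal L/2}W\Omega$. Since $(\ee^{-y/2}-1)^2\le y^2(1+\ee^{-y})$,
\[
\Vert(\tilde W-W)\Omega\Vert^2\le\beta^2\big(\Vert\dot W\Omega\Vert^2+\Vert\dot W^*\Omega\Vert^2\big)=O(t^{-2})\ ,
\]
where the last step uses both continuity equations. As $\tilde W$ commutes with $\mathcal M$,
\[
\Vert\tilde W^*\tau_t(\mathbf u')\Omega\Vert^2\le\Vert\mathbf u'^2\Omega\Vert\,\Vert W^*W\Omega\Vert\le C\ .
\]
Using Lemma \ref{euler} (iii) and $\Vert\mathbf m'\Vert\le C\sqrt t$, we get, up to $o(1)$,
\begin{align*}
\varrho(W^*\tau_t(W'))&=\langle\tau_t(\mathbf m')\Omega,\tilde W^*\tau_t(\mathbf u')\Omega\rangle\\
&=\langle\mathbf m'\Omega,\tilde W^*\tau_t(\mathbf u')\Omega\rangle=\langle\mathbf m'W\Omega,\tau_t(\mathbf u')\Omega\rangle\ .
\end{align*}
By Lemma \ref{euler} (ii), we may replace $\tau_t(\mathbf u')$ by a field at time zero, apply Wick's rule, and substitute back. The two pairings in which $\tau_t(\mathbf u')$ meets $\mathbf m$ or $\mathbf m'$ are asymptotically the same as at time zero, again by (iii). Hence
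\[
\varrho\big(W^*(W'-\tau_t(W'))\big)=\varrho(\mathbf m\mathbf m')\,\varrho\big(\mathbf u(\mathbf u'-\tau_t(\mathbf u'))\big)+o(1)\ .
\]
Insert Lemma \ref{euler} (i), integrate over $x/t$ with Plancherel's formula, and take twice the real part.
\end{proof}

\begin{proposition}[Existence]\label{exist}
The limit (\ref{D}) exists and is finite. With $c_s$ the density of $\mathsf c_s$,
\[
D=\frac12\lim_{s\to\infty}\langle[c_s],|\mathsf A|[c_s]\rangle\ .
\]
\end{proposition}

\begin{proof}
Fix $s$ and apply Lemma \ref{split} to $\T(\mathsf m,\mathsf c_s)$ with $\ell=\lambda t$. The density $c_s$ is supported in $(-\infty,0]$, so its translates to the left commute with $m$. Therefore $B\simeq B_K$ with $K(r)=\frac12\mathrm{sgn}(r)(1-|r|/\lambda)_+$, and
\[
\limsup_{t\to\infty}\Big|N_t(\T(\mathsf m,\mathsf c_s))-t^{-1/2}\en{\tau_t(B_K)-B_K}\Big|\le C\lambda^{-1/2}\ .
\]
As $\lambda\to\infty$, $|\mathcal FK(\kappa)|=|\kappa|^{-1}|1-\sin(\lambda\kappa)/(\lambda\kappa)|$ tends to $|\kappa|^{-1}$ and stays below $2|\kappa|^{-1}$. Since $\int\kappa^{-2}(1-\cos(\kappa a))\dd\kappa=\pi|a|$, Lemma \ref{wick} gives
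\[
\lim_{t\to\infty}N_t(\T(\mathsf m,\mathsf c_s))^2=\chi\langle[c_s],|\mathsf A|[c_s]\rangle\ .
\]
Let $s\to\infty$ and use Proposition \ref{finite}.
\end{proof}

\subsection{Positivity of the Conductivity}\label{sectpos}

Step 1 below is the lower bound of \cite{Pr14,MKP,Do1}. The difficulty is to show that its coefficient is non--zero at \emph{every} temperature. We do this by analytic continuation in the spectral parameter, an idea suggested by the integral equation of \cite{TSK}.

\begin{proposition}[Positivity]\label{pos}
The limit in (\ref{Sigma0}) is strictly positive.
\end{proposition}

\begin{proof}
\emph{Step 1: A lower bound.} Let $\mathsf u=(u,j)$ be a centered conservation law and $\Gamma:=\sum_{x,y}\varrho(m_xm_yj)$. Multiply the identity $\varrho(\partial_t(mm_xu_y))=0$ by $y$ and sum over $x,y$. This gives $\Gamma=\sum_{x,y}\varrho(Im_xu_y)$.

Let $Y:=\sum_r(1-\eta|r|)_+mu_r$. Then $\langle I,Y\rangle_{\mathrm{ex}}\to\Gamma$ as $\eta\downarrow0$. By (\ref{rules}) and Lemma \ref{bil}, $\en Y^2\le C/\eta$ and $\en{\dot Y}^2\le C\eta$. The Cauchy--Schwarz inequality in the spectral representation of $\mathcal L(0)$ gives
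\[
|\langle I,Y\rangle_{\mathrm{ex}}|^2\le\Sigma_0(\eta)\big(\eta\en Y^2+\eta^{-1}\en{\dot Y}^2\big)\le C\Sigma_0(\eta)\ .
\]
So it suffices to find a conservation law with $\Gamma\ne0$.

\emph{Step 2: Such a law exists unless $\chi=1/4$.} Take $s=1$, $z_-=z$ and $z_+=-1/z$. At $z=1$, $R$ is the swap of carrier and site. Up to a constant, $H_0$ is then the original chain with the carrier inserted as one more site.

For $z=\ee^{i\theta}$ with $\theta$ small, conjugation by the next $R_x$ multiplies $\Vert(1-\E)X\Vert$ by at most $4\Vert R-\mathrm{swap}\Vert\le1/2$. So Lemma \ref{hat} applies, with exponential convergence in norm. After centering, it yields a conservation law with current $j=(\partial_\theta\tilde h_0)^\wedge+\mathrm{const}$. By (A3), its coefficient is $\Gamma=\partial_\gamma^2\varrho_\gamma(j)|_{\gamma=0}$.

Let $Z(z,\gamma)$ be the infinite--volume limit of the ratio of the partition functions of $H_0$ and $H$, with the field $\gamma$ acting also on $k-1/2$. It is the expectation in $\varrho_\gamma$ of the partial trace of $\ee^{\gamma(k-1/2)}\ee^{-\beta H_0}\ee^{\beta H}$. The operator $\tilde h_0$ is holomorphic on the Riemann sphere without $\{0,\pm q,\pm1/q\}$. By (A1) and (A3),
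\[
\Lambda(z):=\partial_\gamma^2\log Z(z,\gamma)|_{\gamma=0}
\]
is meromorphic there.

We compute $\Lambda$ at two points. At $z=1$, $\log Z$ is the pressure plus a constant, so $\Lambda(1)=\chi$. As $z\to\infty$, $L/z\to q^{|k-n|}$ and $L^{-1}L'$ tends to a scalar. For each value of $k$, $H_0$ is then similar to $H$ up to this scalar, through $\prod_{x\ge0}q^{\pm n_x}$ in every finite volume. So $Z(\infty,\gamma)$ is proportional to $\cosh(\gamma/2)$, and $\Lambda(\infty)=1/4$.

For small real $\theta$, use (\ref{move}) to send the impurity to $-\infty$. By clustering, the expectation of $A$ in the Gibbs state of $H_0$ with field $\gamma$ equals $\varrho_\gamma(\hat A)$. Hence $\partial_\theta\log Z=-\beta\varrho_\gamma(j)$ up to a term independent of $\gamma$, and $\partial_\theta\Lambda=-\beta\Gamma$. If $\Gamma$ vanished for all small $\theta$, then $\Lambda$ would be constant and $\chi=1/4$.

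\emph{Step 3: $\chi\ne1/4$.} We use the expansions of \cite{To,AN}.

Let $V\le-2$. Up to a constant, $-h_x$ is the swap of two sites plus a non--negative multiple of the projection onto $n_{x-1}=n_x$. Expand $\ee^{-\beta H}$ in powers. Each trace becomes a sum over configurations that are constant on the classes of an equivalence relation. So $\varrho(mm_x)\ge0$ for all $x$.

Now $\varrho(mm_1)=-\beta^{-1}\partial_V\mathrm P$ is analytic and non--increasing in $V$. If it vanished at some $V<-2$, it would vanish on $[V,-2]$, hence everywhere. This is impossible because $\mathrm P\ge\beta|V|/4$. Thus $\chi>1/4$.

Let $V>2$. Up to a constant and a telescoping term, $-h_x$ equals $e_x:=|\phi\rangle\langle\phi|$ with $\phi:=|q|^{1/2}|01\rangle+|q|^{-1/2}|10\rangle$. These are Temperley--Lieb generators. The trace of a word in the $e_x$ against $\ee^{\gamma\sum m_x}$ is a product over loops in an annulus. Contractible loops have weight $V$ and the others have weight $2\cosh(\gamma/2)$. There are at most as many non--contractible loops as sites.

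So the pressure $\tilde{\mathrm P}$ of the weight $\ee^{\beta\sum e_x+\gamma\sum m_x}$ is a convex function of $y:=\log(2\cosh(\gamma/2))$, with slope at most $1$. Its slope at $\gamma=0$ is $4\chi$. If $\chi=1/4$, then $\tilde{\mathrm P}-y$ is constant. The bound $e_x\le V(2-n_{x-1}-n_x)$ shows, as $\gamma\to\infty$, that this constant is at most $0$. At $\gamma=0$, Jensen's inequality shows that it is at least $\beta V/4>0$. Thus $\chi<1/4$.
\end{proof}

\end{document}
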